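# Polylogarithmic-Time Dynamic Cost Approximation for Facility Location, and the Price of Adaptivity

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how fast the optimal cost of uniform facility location can be approximated when points of an arbitrary metric space are inserted and deleted. At most $n$ points are present at any time, and the algorithm may query the distance between any two of them.

(1) Against an *oblivious* adversary, we maintain an $O(1)$-approximation in $O(\log^8 n)$ expected amortized update time. Earlier constant-factor algorithms, which also maintain a solution, need polynomial update time even in high-dimensional Euclidean space.

(2) Against an *adaptive* adversary, which sees only the reported estimates, the update time of an $\alpha$-approximation is $n^{\Theta(1/\alpha)}$ for every sufficiently large constant $\alpha$. The lower bound counts distance queries and is unconditional.

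To our knowledge, this is the first exponential separation between the two adversaries for a natural dynamic estimation problem.

## 1 Introduction

Facility location is one of the basic models of metric clustering. Given a multiset $P$ of points in a finite metric space $(\mathcal X,d)$, we open a set $F$ of facilities and connect each point to its nearest facility. All facilities have the same opening cost, which we scale to $1$. The optimal cost is
$$\mathrm{OPT}(P)=\min_{F\subseteq\mathcal X}\Big(|F|+\sum_{p\in P}d(p,F)\Big).$$
Requiring $F\subseteq P$ changes this value by a factor of at most $2$. An *$\alpha$-approximation* is a number in $[\mathrm{OPT}(P),\alpha\cdot\mathrm{OPT}(P)]$.

In the *fully dynamic* problem, $P$ starts empty and undergoes two operations: 1) **Insert**$(p)$ and 2) **Delete**$(p)$. A bound $n\ge |P|$ is known. The algorithm receives only a handle for each point, can ask in unit time for the distance between any two points currently in $P$, and reports an estimate after every update. An *oblivious* adversary fixes all updates in advance. An *adaptive* adversary may choose each update after seeing the earlier estimates, but it sees neither the coins nor the queries of the algorithm.

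Table 1 lists known algorithms. Unless the metric is low-dimensional, they all have polynomial update time for constant approximation.

| metric | approximation | update time |
|---|---|---|
| arbitrary | $O(1)$ | $O(n\log n)$ [CHP+19] |
| doubling dimension $\kappa$ | $O(1)$ | $\tilde O(2^{O(\kappa^2)})$ [GHL18] |
| $\mathbb R^D$ | $O(c)$ | $\tilde O(\mathrm{poly}(D)\,n^{1/c+o(1)})$ [BGJ+24] |

*Table 1: Known dynamic algorithms. They maintain a solution as well as its cost.*

| adversary | approximation | update time |
|---|---|---|
| oblivious | $O(1)$ | $O(\log^8 n)$, Theorem 1.1 |
| adaptive | $O(L)$ | $O(L\,n^{1/L}\log^9 n)$, Theorem 1.2 |
| adaptive | any constant $\alpha$ | $\Omega(n^{1/(36\alpha)})$, Theorem 1.3 |

*Table 2: Our bounds for maintaining the cost alone, in arbitrary metrics.*

Henzinger and Peng [HP21] showed that a value can be much cheaper to maintain than a solution. They turned a sublinear-time estimator for the weight of a minimum spanning forest into a dynamic algorithm, by rerunning it once enough updates have accumulated to pay for the run. Facility location also has a sublinear-time estimator, which takes $O(n\log^2n)$ time [BCIS05]. An update changes $\mathrm{OPT}$ by at most $1$, so the same scheme gives update time $\tilde O(n/\mathrm{OPT})$. This is nearly linear when the optimum is small. *Can the cost be approximated in polylogarithmic update time in every metric?*

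We show that it can. Below, "with high probability" means that each estimate is correct with probability at least $1-n^{-c}$, for any desired constant $c$.

**Theorem 1.1.** *There is a fully dynamic algorithm that, against an oblivious adversary, maintains a $1920$-approximation of $\mathrm{OPT}(P)$ with high probability. Its expected amortized update time is $O(\log^8n)$.*

The algorithms of [HP21] also withstand adaptive adversaries. For such adversaries we obtain a trade-off.

**Theorem 1.2.** *For every integer $1\le L\le\log_2 n$, there is a fully dynamic algorithm that, against an adaptive adversary, maintains a $3840L$-approximation of $\mathrm{OPT}(P)$ with high probability. Its expected amortized update time is $O(L\,n^{1/L}\log^9n)$.*

One may hope that the gap between these theorems can be closed. The known separations between the two adversaries concern specially designed problems [BKM+22], or search problems under a complexity hypothesis [BBF+26], or a stronger adversary that shapes the metric while answering queries [BEF+23]. This leaves a second question. *Is there a natural estimation problem for which seeing the estimates alone provably helps the adversary?* Facility location is such a problem.

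**Theorem 1.3.** *Let $\alpha\ge1$ be a constant. Suppose that, against every adaptive adversary, each estimate of a fully dynamic algorithm is an $\alpha$-approximation of $\mathrm{OPT}(P)$ with probability $1-o(1)$. Then its expected amortized number of distance queries is $\Omega(n^{1/(36\alpha)})$. This holds even if all distances are $0$ or $1$.*

**Corollary 1.4.** *For every constant $\alpha\ge3840$, the update time needed for an $\alpha$-approximation is polylogarithmic against an oblivious adversary, and $n^{\Theta(1/\alpha)}$ against an adaptive one.*

*Proof.* Combine Theorems 1.1 and 1.3 with Theorem 1.2 for $L=\lfloor\alpha/3840\rfloor$. ∎

We have not optimized constants or logarithmic factors. The upper bounds apply to $\mathbb R^D$ at an extra factor of $D$ in the time. The lower bound is specific to the distance-query model, and its proof uses that deleted points cannot be queried. We do not know whether it survives when they can.

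### 1.1 Our techniques

Our algorithms resemble those of [HP21], which build on [CRT05, GP13]. The objective is written as a sum of local counts over logarithmically many thresholds. These counts are sampled, with an additive error that the optimum can absorb. The sampling is redone only when the updates have paid for it.

The obstacle is that one local computation, done for a newly inserted point, may have to scan all $n$ older points. Far fewer than $n$ updates can make its result obsolete.

**The oblivious algorithm.** We design local counts in which *a point looks only at points that are at least as new as itself*. We can then split $P$ into batches by age [BS80] and amortize the work of each batch separately. A sampled point in a batch of size $m$ scans $\tilde O(m)$ points during the life of the batch, and $m$ updates pay for this.

Counting the points that have no newer neighbor would charge one cluster at many scales. We therefore subtract the points that have exactly one newer neighbor. For exact duplicates, this is the estimator of Alon, Matias and Szegedy [AMS99] for the number of items of frequency one. In a metric, using two radii keeps the difference nonnegative, and we show that it loses only a constant factor over all scales together. A random order inside each batch keeps deletions cheap.

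**The adaptive algorithm.** With $L$ batches we can add up their separate costs and lose a factor of $L$. Each batch only shrinks, so its estimate changes $O(\log n)$ times. We draw fresh randomness after each change, as in the sketch switching of [BJWY20].

**The lower bound.** We hide a few important points among many duplicates, so that an algorithm can find only a small sample of them. The adversary repeatedly inserts copies of random subsets of the hidden points. It identifies the sample by correlating the estimates with its own choices, and then neutralizes it. This is a fingerprinting attack [Tar08, HU14, SU15], of the kind used in [BKM+22] and against cardinality sketches in [CNS+24]. One such attack gives an error factor of at most $2$. We nest $\Theta(\alpha)$ attacks in a tree and combine them by a hybrid argument.

### 1.2 Other related work

The radii that underlie the estimator of [BCIS05] are due to Mettu and Plaxton [MP03]. Czumaj and Sohler [CS09] gave a sublinear-time estimator for metric minimum spanning trees. Facility location cost has also been studied in Euclidean data streams [CJK+22], where the resource is space. For streams, the two adversaries were separated in [KMNS21].

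## 2 Preliminaries

Let $n\ge2$, $\ell=\lceil\log_2n\rceil$ and $R=\{1,1/2,\dots,2^{-\ell}\}$. We write $B(x,\rho)$ for the points of $P$ within distance $\rho$ of $x$. The function $\mathrm{OPT}$ is monotone and subadditive, and $1\le\mathrm{OPT}(P)\le|P|$ for $P\ne\emptyset$. When $P$ is empty, our algorithms report $0$.

For each *scale* $r\in R$, let $S_r$ contain each point of $P$ with probability $r$. All these choices are independent. Let $\succ$ be any total order on $P$, possibly random. We say that $q$ is *higher* than $p$ if $q\succ p$. At scale $r$, define for $p\in S_r$
$$h_\rho(p)=|\{q\in S_r:\ q\succ p,\ d(p,q)\le\rho\}|.$$

- We call $p$ a *leader* if $h_r(p)=0$.
- We call $p$ a *runner-up* if $h_r(p)=h_{2r}(p)=1$. It then *cancels* the unique higher point of $S_r$ within distance $r$.

Let $\varphi_r(p)$ be $1$ for a leader, $-1$ for a runner-up, and $0$ otherwise. Put $Z_r=\sum_{p\in S_r}\varphi_r(p)$ and $Z=\sum_{r\in R}Z_r$.

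**Lemma 2.1.** *Every runner-up cancels a leader, and no leader is cancelled twice. Hence $Z_r$ is the number of uncancelled leaders.*

*Proof.* Let $p$ cancel $x$. If $x$ is not a leader, some $y\in S_r$ has $y\succ x$ and $d(x,y)\le r$. Then both $x$ and $y$ count towards $h_{2r}(p)$, a contradiction. If $p\succ p'$ both cancel $x$, then both $x$ and $p$ count towards $h_{2r}(p')$, again a contradiction. ∎

The next lemma plays the role that the threshold formula for spanning forests plays in [HP21]. Its lower bound adapts the argument of [MP03, BCIS05].

**Lemma 2.2.** *Let $P\neq\emptyset$. Then $\mathrm{OPT}/17\le\mathbb E[Z]\le16\,\mathrm{OPT}$. The total number $\Lambda$ of leaders over all scales satisfies $\mathbb E[\Lambda^2]=O(\ell^2\,\mathrm{OPT}^2)$.*

*Proof.* **Lower bound.** Let $\rho_p$ be the largest $r\in R$ with $|B(p,r)|\le1/r$. It exists because $|P|\le2^\ell$. For $r=\rho_p$, the probability that $S_r\cap B(p,r)=\{p\}$ is at least $r(1-r)^{1/r-1}\ge r/e$. In that event $p$ is an uncancelled leader. By Lemma 2.1, $\mathbb E[Z]\ge\sum_p\rho_p/e$.

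Process the points by nondecreasing $\rho_p$, and open $p$ unless an open facility lies within distance $4\rho_p$. The connection cost is at most $4\sum_p\rho_p$. The balls $B(p,2\rho_p)$ around open points are disjoint.

Every $q$ in such a ball has $\rho_q\ge\rho_p$. Otherwise $\rho_q\le\rho_p/2$, so $q$ was processed earlier, and its facility lies within $2\rho_p+4\rho_q\le4\rho_p$ of $p$. Moreover, either $\rho_p=1$ or the ball has more than $1/(2\rho_p)$ points. In both cases the radii $\rho_q$ in the ball sum to at least $1/2$.

So at most $2\sum_p\rho_p$ facilities are opened, and $\mathrm{OPT}\le6\sum_p\rho_p\le17\,\mathbb E[Z]$.

**Upper bound.** Let $F$ be optimal and $C=\sum_pd(p,F)$. List $F$ in farthest-first order. Let $g(a)$ be the distance from $a$ to its predecessors, with $g=\infty$ for the first facility. The set $F_\rho=\{a\in F:g(a)>\rho\}$ has pairwise distances greater than $\rho$, and every facility is within $\rho$ of it.

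Call $p\in S_r$ an *outlier* if $d(p,F)>r/4$, and let $O_r$ be the number of outliers. Then
$$\sum_r\mathbb E[O_r]=\sum_{p}\ \sum_{r\in R:\ r<4d(p,F)}r\le8C.\tag{1}$$
Every other point of $S_r$ lies in a ball $B(a,r/2)$ with $a\in F_{r/4}$. Each such ball contains at most one leader. Thus $\Lambda\le(\ell+1)|F|+\sum_rO_r$. The last sum is a sum of independent indicators, so (1) gives the bound on $\mathbb E[\Lambda^2]$.

Call $a\in F_{r/4}$ *crowded* if another member of $F_{r/4}$ is within distance $5r$. Let $M_r=F_{r/4}\setminus F_{10r}$. A crowded facility in $F_{10r}$ has a member of $M_r$ within distance $5r$, and no two facilities of $F_{10r}$ share one. So at most $2|M_r|$ facilities are crowded. Each facility belongs to $M_r$ for at most six scales, so $\sum_r|M_r|\le6|F|$.

Now let $a\in F_{r/4}$ be uncrowded, and suppose that $B(a,r/2)$ contains an uncancelled leader $x$ and at least one more point of $S_r$. Then $x$ is the highest point of $S_r$ in this ball. Let $p$ be the second highest. Since $p$ does not cancel $x$, there is a point $y\in S_r\setminus\{x\}$ with $y\succ p$ and $d(p,y)\le2r$.

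This point lies outside $B(a,r/2)$ and within $5r/2$ of $a$. It must be an outlier, as otherwise a second member of $F_{r/4}$ would be within $3r$ of $a$. We charge $x$ to $y$. Uncrowded facilities are more than $5r$ apart, so no outlier is charged twice.

Adding the leaders that are themselves outliers, we obtain
$$Z_r\le2O_r+2|M_r|+\sum_{a\in F}\mathbf 1\big[\,|S_r\cap B(a,r/2)|=1\,\big].\tag{2}$$
Fix $a$ and let $\mu_r=r\,|B(a,r/2)|$. The indicator in (2) has expectation at most $\min\{\mu_r,\ \mu_re^{1-\mu_r}\}$. When $r$ doubles, $\mu_r$ at least doubles. So the scales with $\mu_r\le1$ contribute at most $2$ in total, and the others at most $\sum_{i\ge0}2^ie^{1-2^i}<2$. Summing (2) over all scales gives $\mathbb E[Z]\le16C+12|F|+4|F|=16\,\mathrm{OPT}$. ∎

## 3 A Dynamic Algorithm against an Oblivious Adversary

We first state a data structure that works for a given upper bound $k$ on the optimum. It has an operation **Estimate**, which may be called at most once after each update. A call is *legal* if $1\le\mathrm{OPT}(P)\le k$ at that time.

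**Theorem 3.1.** *For every $k\in\{1,2,4,\dots,2^\ell\}$, there is a data structure with the following properties for every fixed sequence of $N$ updates.*

*(a) The answer $\hat Z_k$ of a call does not depend on which earlier calls were made. If the call is legal, then with high probability*
$$\mathrm{OPT}/17-k/120\le\hat Z_k\le16\,\mathrm{OPT}+k/120.$$

*(b) Whichever calls are made, the total time of the updates and legal calls is bounded by one random variable of expectation $O(N\log^7n)$. Every other call adds $\tilde O(n^2)$ time.*

We prove this in Section 3.1. Our algorithm searches for $k$ from above, so that it has no reason to make an illegal call.

> **ObliviousEstFL** ▷ maintaining an estimate of $\mathrm{OPT}(P)$
>
> 1. Pass each update to the data structures of Theorem 3.1 for all $k\in\{1,2,\dots,2^\ell\}$.
> 2. After the update, if $P\neq\emptyset$, set $k=2^\ell$.
> 3. While $k>1$ and **Estimate** returns $\hat Z_k<k/60$, halve $k$.
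> 4. Report $k$.

*Proof of Theorem 1.1.* Fix an update. With high probability, the inequalities in (a) hold simultaneously for all $k\ge\mathrm{OPT}$. Assume that they do.

Initially $k\ge n\ge\mathrm{OPT}$. Whenever $k$ is halved, we have $\mathrm{OPT}<17(k/60+k/120)<k/2$. So all calls are legal, and the reported value is at least $\mathrm{OPT}$. At termination either $k=1$, or $16\,\mathrm{OPT}\ge k/60-k/120$. In both cases $k\le1920\,\mathrm{OPT}$.

By (b), updates and legal calls take $O(N\log^8n)$ expected time over all $k$. We may take the failure probability in (a) to be at most $n^{-3}$. Illegal calls then add $O(1)$ expected time per update. ∎

### 3.1 Proof of Theorem 3.1

**Batches.** We partition $P$ into *batches*, with at most one batch at each level $0,\dots,\ell$. At update number $\tau$, let $j\le\ell$ be the largest integer such that $2^j$ divides $\tau$. We merge the points remaining at levels at most $j$, together with the inserted point if there is one, into a new batch at level $j$. The lower levels become empty.

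Apart from these merges, batches only lose points. A batch at level $j$ has the following properties.

- It has at most $2^j$ points and lives for at most $2^j$ updates.
- At most $N/2^j$ batches are created at level $j$.
- The lower-level batches that exist during its life have total initial size at most $j2^{j-1}$.

The batches depend only on the update sequence. Points at lower levels are newer, and we make them higher in the order $\succ$.

**Preprocessing a batch.** The data structure consists of independent *trials*. We describe one of them.

When a batch $A$ is created, we order its points uniformly at random, which defines $\succ$ inside $A$. For every scale $r$, we draw $A\cap S_r$ and store it in an array, highest point first. We *mark* each entry independently with probability $1/k$ and put the marked points in a *worklist*. This takes $O(|A|)$ time per scale and makes no distance queries.

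The trial will return
$$X=k\sum_{r\in R}\ \sum_{p\in S_r\text{ marked}}\varphi_r(p),$$
where the sum ranges over points currently present.

**Resumable scans.** Fix a scale $r$. Let $A'$ be the batch of $p$ or a batch at a lower level, and let $\rho\in\{r,2r\}$. The routine $\mathrm{Count}(p,A',\rho)$ stores a pointer into the array of $A'$ and at most two *witnesses*. Both are kept between calls, and the pointer is initially at the start of the array.

A call first discards deleted witnesses. It then advances the pointer until it has two witnesses, reaches $p$, or reaches the end of the array. Deleted entries are skipped, and any other entry becomes a witness if it is within distance $\rho$ of $p$. The call returns the number of witnesses.

Since $A'$ only loses points, the result is the number of present points of $A'\cap S_r$ that are higher than $p$ and within distance $\rho$ of it, capped at $2$.

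**Handling updates and calls.** Each scale $r$ is handled as follows.

> **Trial** ▷ maintaining the contribution of scale $r$ to $X$
>
> 1. On the deletion of $q$, flag $q$ as deleted. Return every point registered with $q$ to its worklist, unless it is already there.
> 2. On **Estimate**, for every batch $A$ and every $p$ in its worklist:
>    - (a) If $p$ is deleted, remove it from the worklist.
>    - (b) Otherwise, if $\mathrm{Count}(p,A,r)=2$, remove $p$ from the worklist and register it with its two witnesses.
>    - (c) Otherwise call $p$ *open*. Run $\mathrm{Count}(p,A',\rho)$ for both radii, for $A'=A$ and for all batches at lower levels. This determines $\min\{2,h_r(p)\}$ and $\min\{2,h_{2r}(p)\}$. Add $k\varphi_r(p)$ to $X$.

**Correctness.** A present marked point outside the worklist has two present witnesses, so $\varphi_r(p)=0$. The trial therefore returns exactly $X$, regardless of earlier calls.

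Given the samples and the order, $X$ has mean $Z$ and variance at most $k\sum_{r,p}\varphi_r(p)^2\le2k\Lambda$. Here we used Lemma 2.1, which also gives $0\le Z\le\Lambda$. For a legal call, Lemma 2.2 yields
$$\mathrm{Var}[X]\le2k\,\mathbb E[\Lambda]+\mathbb E[\Lambda^2]=O(\ell^2k^2).$$
By Chebyshev's inequality, the mean of $O(\ell^2)$ trials is within $k/120$ of $\mathbb E[Z]$ with probability at least $3/4$. We let $\hat Z_k$ be the median of $O(\ell)$ independent such means. Part (a) follows from a Chernoff bound and Lemma 2.2.

**Running time.** Each execution of step 2(b) for a point $p$ moves its pointer. Indeed, either it is the first execution for $p$, or one of its witnesses has been deleted since the previous one. We charge the registration, and the later return to the worklist, to this move. Step 2(a) costs $O(1)$ per point. It remains to bound the pointer moves and step 2(c).

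**Claim 3.2.** *Fix a trial, a scale $r$, and a batch $A$ at level $j$. Whichever calls are made, the work for the marked points of $A$ in legal calls is bounded by one random variable of expectation $O(\ell^22^j)$.*

*Proof.* Let $\tau$ be the first time in the life of $A$ at which $\mathrm{OPT}\le k$. If there is none, no call is legal. Let $F$ be optimal at time $\tau$, with connection cost $C$. Both $\tau$ and $F$ depend only on the update sequence.

Partition the points of $A\cap S_r$ present at time $\tau$ into *groups*. Points within $r/2$ of $F$ are grouped by their nearest facility, and every other point is a group of its own. Each group has diameter at most $r$. The expected number of groups is at most
$$|F|+r\cdot\frac{C}{r/2}\le2k.$$

Condition on $S_r$, and let $m\le2^j$ be the length of the array of $A$. List a group as $p_1,p_2,\dots$ by decreasing deletion time, with points that are never deleted coming first. This list is independent of the random order of $A$. As long as $p_i$ is present, so are $p_1,\dots,p_{i-1}$. This has two consequences.

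First, for $i\ge2$, the pointer of $\mathrm{Count}(p_i,A,r)$ never passes the second highest of $p_1,\dots,p_i$. By that position it has either found two witnesses or reached $p_i$. The expected position of that point is $2(m+1)/(i+1)$. The same bound holds trivially for $i=1$.

Second, $p_i$ can be open only if it is one of the two highest among $p_1,\dots,p_i$. This has probability at most $2/i$. In that case all its scans together make $O(\ell2^j)$ pointer moves, by the third property of batches. It also incurs $O(\ell)$ overhead in each of at most $2^j$ calls.

So if $p_i$ is marked, the bound on its work has expectation $O(\ell2^j/i)$. It is marked independently with probability $1/k$. Summing over $i$ gives $O(\ell^22^j/k)$ per group, and there are at most $2k$ groups in expectation. ∎

Summing Claim 3.2 over all batches gives $O(N\ell^3)$ for each trial and scale. This also covers the preprocessing and the cost of going through the levels in each call. There are $\ell+1$ scales and $O(\ell^3)$ trials, so the total is $O(N\ell^7)$.

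Finally, in any single call, each of at most $n$ points makes $O(n)$ pointer moves per trial and scale. This proves part (b), and with it Theorem 3.1. ∎

## 4 A Dynamic Algorithm against an Adaptive Adversary

We first treat a set that only loses points.

**Lemma 4.1.** *Let $Q$ be a set of $m\le n$ points undergoing adaptive deletions. A $3840$-approximation of $\mathrm{OPT}(Q)$ can be maintained with high probability, in expected total time $O(m\log^9n)$.*

We use the following algorithm.

> **DecrementalEstFL**
>
> 1. Set $v=|Q|$. Start a copy of **ObliviousEstFL** and insert $Q$ into it.
> 2. Pass each deletion to the current copy.
> 3. Initially and after each deletion, while $Q\ne\emptyset$ and the current copy reports $k\le v/2$: set $v=k$, discard the copy, and insert the current $Q$ into a copy with fresh randomness.
> 4. Report $v$, or $0$ if $Q=\emptyset$.

*Proof.* Each replacement at least halves $v$, and $v\ge1$. So at most $\ell+1$ copies are used.

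Fix one copy and all randomness outside it. Consider the run in which the reports of this copy are ignored, so that it is never replaced. In that run the copy receives at most $2m$ updates, which do not depend on its coins. The real run agrees with that run up to and including the update at which the copy is replaced. Hence Theorem 1.1 applies to the copy. With high probability all its reports are correct, and its expected time is $O(m\log^8n)$.

Suppose that all copies are correct. The value $v$ was an upper bound on $\mathrm{OPT}(Q)$ when it was set, and it remains one by monotonicity. After step 3 we also have $v<2k\le3840\,\mathrm{OPT}(Q)$. ∎

*Proof of Theorem 1.2.* Let $\lambda=\lceil n^{1/L}\rceil$. We partition $P$ into parts $P_0,\dots,P_{L-1}$. At update $\tau$, let $j\le L-1$ be the largest integer such that $\lambda^j$ divides $\tau$. We merge $P_0,\dots,P_j$ and the inserted point, if any, into a new part $P_j$, and we empty the lower parts. We then start Lemma 4.1 on $P_j$ with fresh randomness. The reported value is the sum of the estimates of the parts.

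Between merges a part only loses points. The other parts may be regarded as belonging to its adversary, so Lemma 4.1 applies. By subadditivity and monotonicity,
$$\mathrm{OPT}(P)\le\sum_j\mathrm{OPT}(P_j)\le L\cdot\mathrm{OPT}(P).$$
This gives the approximation factor.

Part $P_j$ has at most $\lambda^{j+1}$ points and is built at most once per $\lambda^j$ updates. It therefore contributes $O(\lambda\log^9n)$ to the expected amortized time. ∎

## 5 A Lower Bound: Proof of Theorem 1.3

Let $\mathcal X$ be a sufficiently large set of *locations* at pairwise distance $1$. Then $\mathrm{OPT}(P)$ is the number of occupied locations, and a query tells whether two points share a location. Set
$$L=\lfloor16\alpha\rfloor+1,\qquad T=\big\lfloor(n/4)^{1/(L+1)}\big\rfloor,\qquad\sigma=8L^{(L+3)/2}\sqrt T.$$
Hidden constants in this section depend on $L$, and $n$ tends to infinity.

Let $u$ be the expected number of queries per update against the adversary below. We prove that $u=\Omega(\sqrt T)$. This suffices because $2L+2\le36\alpha$. We may assume $u\le\sqrt T$.

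### 5.1 The adversary

The adversary performs a depth-first traversal of the complete $T$-ary tree of depth $L$. On entering a node at depth $a$, it inserts a batch of $n_a=2T^{L+1-a}$ points. On leaving the node, it deletes this batch. At most $4T^{L+1}\le n$ points are present at once. The total number of updates is $N=2(L+1)n_0$.

**Labels.** There are $T$ *slot labels* and $T$ *padding labels*. Each point at depth $a$ receives an independent label. It gets each slot label with probability $1/n_a$, and otherwise a uniformly random padding label. It is thus a padding point with probability at least $1/2$.

Each padding label has one fixed location. A point with slot label $j$ in the batch of node $w$ is placed at a location $\mathrm{loc}_w(j)$, chosen below. At the root, these are $T$ further distinct locations. Points with different labels never share a location.

**Scores.** Each internal node $v$ keeps a score $\mathrm{sc}_v(j)$ for each slot $j$, initially $0$. The slot is *active at $v$* while $|\mathrm{sc}_v(j)|<\sigma$. For $p\in(0,1)$, let
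$$\psi(p)=\min\{Lp,\ 1,\ L(1-p)\},\qquad\omega(p)=\frac{\psi(p)}{p(1-p)}\le2L.$$

> **Visit**$(w)$ ▷ $w$ is a child of $v$
>
> 1. Draw $p_w$ uniformly from $(0,1)$. Call $w$ *low* if $p_w\le1/L$ and *high* if $p_w\ge1-1/L$.
> 2. For each slot $j$, draw an independent bit $\xi_w(j)$ with mean $p_w$. If $j$ is active at $v$ and $\xi_w(j)=1$, let $\mathrm{loc}_w(j)$ be a location never used before. Otherwise let $\mathrm{loc}_w(j)=\mathrm{loc}_v(j)$.
> 3. Insert the batch of $w$.
> 4. If $w$ is a leaf, let $Y_w=1$ if the reported estimate exceeds $4\alpha T$, and $Y_w=0$ otherwise. If $w$ is internal, visit its children and let $Y_w=\frac1T\sum_{c\text{ low child of }w}Y_c$.
> 5. Delete the batch of $w$.
> 6. For each slot $j$ active at $v$, add $D_w(j)=Y_w\,\omega(p_w)\,(\xi_w(j)-p_w)$ to $\mathrm{sc}_v(j)$. For inactive $j$, put $D_w(j)=0$.

We have $Y_w\in[0,1]$ and $|D_w(j)|\le2L$. Scores therefore always have absolute value below $\sigma+2L$. We write $\mathcal H_w$ for the complete history before the visit to $w$.

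### 5.2 The algorithm exposes few slots

A slot $j$ becomes *exposed at $v$* when the algorithm queries two points with slot label $j$, one from the batch of $v$ or of an ancestor of $v$, and the other from the batch of a proper descendant of $v$. Let $E_v$ be the set of slots that are ever exposed at $v$.

**Lemma 5.1.** *If $v$ is a uniformly random node at a given depth less than $L$, then $\mathbb E|E_v|\le s$, where $s=32L(L+1)u$.*

*Proof.* Call a point *matched* if it has a slot label and is ever queried together with another point of the same label. Fix a point $z$ at depth $a$, and fix all randomness except the label of $z$.

Consider the *null run*, in which $z$ has a private label and a private location. Let $y_1,y_2,\dots$ be the points queried together with $z$ in this run, in order. Let $m$ be the minimum of $T$ and the length of this list. The real run agrees with the null run until it makes a query between $z$ and a point with the label of $z$. So $z$ is matched only if its slot label occurs among the $y_i$. This has probability at most $m/n_a$.

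With probability at least $1/4$, the point $z$ has a padding label that differs from the labels of $y_1,\dots,y_{\lfloor m/2\rfloor}$. In this event the real run makes at least $m/2$ queries involving $z$. Let $Q_z$ be the number of queries involving $z$ in the real run. We have shown $\mathbb E[Q_z]\ge m/8$. Averaging over the fixed randomness gives
$$\Pr[z\text{ is matched}]\le8\,\mathbb E[Q_z]/n_a.$$

Since $\sum_z\mathbb E[Q_z]\le2uN$, the expected number of matched points at depth $a$ is at most $16uN/n_a$. There are $T^a$ nodes at that depth, and $T^an_a=n_0$. So a random one of them has at most $16uN/n_0=32(L+1)u$ matched points in expectation.

Each slot in $E_v$ yields a distinct matched point in one of the at most $L$ batches on the path from the root to $v$. ∎

**Lemma 5.2.** *Let $v$ be an internal node. Let $\chi\in\{0,1\}$ be determined by the history before its first child is visited. Then the final scores at $v$ satisfy*
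$$\mathbb E\Big[\chi\sum_j\mathrm{sc}_v(j)\Big]\le2(\sigma+2L)\,\mathbb E|E_v|.$$
*Moreover, the expected number of slots that become inactive at $v$ is at most $\mathbb E|E_v|+T/(16L^{L+1})$.*

*Proof.* Fix a slot $j$. For a child $w$ of $v$, let $e_w$ indicate that $j$ is still unexposed at $v$ when the visit to $w$ ends. We claim that
$$\mathbb E[e_wD_w(j)\mid\mathcal H_w]=0.\tag{3}$$

Fix $\mathcal H_w$ and all randomness of the visit except $\xi_w(j)$. This bit affects only the answers to queries that expose $j$ at $v$. Here we use that only present points can be queried. The adversary makes no other use of the bit before step 6.

The runs with $\xi_w(j)=0$ and $\xi_w(j)=1$ thus agree until such a query is made. Hence $e_w$ is the same in both runs, and if $e_w=1$, so is $Y_w$. The product $e_wY_w$ therefore does not depend on $\xi_w(j)$. Since this bit has mean $p_w$, (3) follows.

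By (3), the partial sums $M_t$ of $e_wD_w(j)$ over the first $t$ children form a martingale. It equals the score of $j$ until the visit in which $j$ is exposed, and it is constant from then on. So $\mathrm{sc}_v(j)=M_T$ if $j\notin E_v$, and in any case $|\mathrm{sc}_v(j)-M_T|\le2(\sigma+2L)$. As $\mathbb E[\chi M_T]=0$, summing over $j$ proves the first statement.

A slot outside $E_v$ becomes inactive only if $\max_t|M_t|\ge\sigma$. By Kolmogorov's inequality for martingales, this has probability at most $4L^2T/\sigma^2=1/(16L^{L+1})$. Summing over the $T$ slots proves the second statement. ∎

### 5.3 Putting it together

The next lemma is a form of the standard fingerprinting identity [SU15]. It shows that an algorithm which distinguishes high nodes from low nodes drives the scores up.

**Lemma 5.3.** *For every node $w$ other than the root,*
$$\mathbb E\Big[\sum_jD_w(j)\ \Big|\ \mathcal H_w\Big]=L\cdot\mathbb E\big[Y_w\,(\mathbf 1[w\text{ high}]-\mathbf 1[w\text{ low}])\ \big|\ \mathcal H_w\big].$$

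*Proof.* Condition on $\mathcal H_w$, which fixes the active slots. Let $f(p)=\mathbb E[Y_w\mid p_w=p]$. The value $Y_w$ depends on $p_w$ only through the bits of the active slots. So $f$ is a polynomial, and differentiating the probabilities of these bits gives
$$f'(p)=\mathbb E\Big[Y_w\sum_{j\text{ active}}\frac{\xi_w(j)-p}{p(1-p)}\ \Big|\ p_w=p\Big].$$
The left side of the lemma is therefore $\int_0^1\psi f'$. Since $\psi(0)=\psi(1)=0$, it equals
$$-\int_0^1\psi'f=L\int_{1-1/L}^1f-L\int_0^{1/L}f.$$
This is the right side. ∎

*Proof of Theorem 1.3.* Let $w_0,\dots,w_L$ be the path from the root to a uniformly random leaf, chosen independently of the run. For $0\le i\le L$, let $\mathcal E_i$ be the event that $w_1,\dots,w_i$ are high and $w_{i+1},\dots,w_L$ are low. It has probability $L^{-L}$, a constant. Put
$$q_i=\Pr[Y_{w_L}=1\mid\mathcal E_i].$$

**Consecutive values are close.** Fix $i\ge1$. Let $v=w_{i-1}$, and let $\chi$ indicate that $w_1,\dots,w_{i-1}$ are all high. Unfolding the definition of $Y$ in step 4 gives
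$$L^{-L}(q_i-q_{i-1})=\mathbb E\big[\chi\,Y_{w_i}\,(\mathbf 1[w_i\text{ high}]-\mathbf 1[w_i\text{ low}])\big].$$
Apply Lemma 5.3 to the $T$ children of $v$, and then Lemmas 5.2 and 5.1. We get
$$TL^{1-L}(q_i-q_{i-1})=\mathbb E\Big[\chi\sum_j\mathrm{sc}_v(j)\Big]\le2(\sigma+2L)s.$$
Since $\sigma=O(\sqrt T)$ and $s=O(u)$, summing over $i$ yields
$$q_L-q_0=O(u/\sqrt T).\tag{4}$$

**The extreme values are far apart.** The estimate read at the random leaf is wrong with probability $o(1)$. This remains true conditioned on $\mathcal E_0$ or on $\mathcal E_L$, because these events have constant probability.

Condition on $\mathcal E_0$. The number of occupied locations at the leaf is at most $2T+\sum_{i=1}^L\sum_j\xi_{w_i}(j)$. Given the values $p_{w_i}$, the double sum has mean and variance at most $T$. So with probability $1-o(1)$ we have $\mathrm{OPT}\le4T$, and a correct estimate is then at most $4\alpha T$. Hence $q_0=o(1)$.

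Condition instead on $\mathcal E_L$. For $1\le i\le L$, count the slots $j$ such that $\xi_{w_i}(j)=1$ and the label $j$ occurs in the batch of $w_i$. Given $p_{w_i}$, this count has mean at least $(1-1/L)(1-1/e)T>0.59\,T$. Its indicators are pairwise nonpositively correlated, so its variance is at most $T$. With probability $1-o(1)$, all $L$ counts are at least $T/2$.

Next we bound the probability that more than $T/4$ slots ever become inactive at one of $w_0,\dots,w_{L-1}$. By Lemmas 5.1 and 5.2, Markov's inequality and a union bound, its unconditional value is at most
$$L\Big(\frac{4s}{T}+\frac1{4L^{L+1}}\Big)=\frac{L^{-L}}4+o(1),$$
where we used $s=O(\sqrt T)$. Conditioned on $\mathcal E_L$, it is at most $1/4+o(1)$.

So with conditional probability at least $3/4-o(1)$, each of $w_1,\dots,w_L$ occupies at least $T/4$ new locations. Then $\mathrm{OPT}\ge LT/4>4\alpha T$, and a correct estimate exceeds $4\alpha T$. Hence $q_L\ge3/4-o(1)$.

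Together with (4), this gives $u=\Omega(\sqrt T)=\Omega(n^{1/(36\alpha)})$. ∎

**Remark.** On these instances, the minimum spanning tree of a nonempty set $P$ has weight $\mathrm{OPT}(P)-1$. Theorem 1.3 therefore also applies to estimating that weight under point updates. In contrast, under edge updates with bounded weights, [HP21] achieve constant update time even against an adaptive adversary.
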